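\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Claim}[Theorem]{Claim}
\newtheorem{Fact}[Theorem]{Fact}
\newtheorem{Question}[Theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\OO}{\mathcal O}
\newcommand{\mm}{\mathfrak m}
\newcommand{\pp}{\mathfrak p}
\newcommand{\Ql}{\overline{\mathbb Q}_l}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\spec}{\operatorname{Spec}}
\newcommand{\Hom}{\operatorname{Hom}}

\title[Hilbert-Kunz polynomials]{The Hilbert-Kunz polynomials of ideals of finite projective dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
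We determine, up to adding a large integer to the leading coefficient, which polynomials are Hilbert-Kunz functions of ideals of finite projective dimension in $d$-dimensional Cohen-Macaulay local rings. They are the integer combinations of products of $\lfloor d/2\rfloor+1$ nonconstant binomial coefficients of total degree at most $d$, and they all occur over a single toric isolated singularity. In particular, the coefficients in degrees at most $d/2$ vanish, as Chan and Kurano conjectured, while those in degrees strictly between $d/2$ and $d$ can be arbitrary integers. The vanishing follows from a more general result: over a complete local domain of dimension $d>0$ containing a field, modules of dimension at most $d/2$ are numerically trivial.
\end{abstract}

\maketitle

\section{Introduction}

Let $(R,\mm)$ be a Cohen-Macaulay local ring of dimension $d\ge1$ and prime characteristic $p$, and let $I$ be an $\mm$-primary ideal of finite projective dimension. In this paper we describe the Hilbert-Kunz functions $e\mapsto\ell_R(R/I^{[p^e]})$ that arise in this way. The description is exact except for a lower bound on the leading coefficient.

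We first recall what is known. For a general $\mm$-primary ideal, Monsky \cite{M} found the leading term $e_{HK}(I)p^{de}$, and the remaining terms can be irregular; see the survey \cite{C}. When $I$ has finite projective dimension and $R$ is $F$-finite with algebraically closed residue field, the singular Riemann-Roch theorem shows that the function is a polynomial $\sum_i\beta_ip^{ie}$ (see \cite{K,CK}). Chan and Kurano \cite[Theorem~1.1]{CK} proved that the \emph{signs} of the $\beta_i$ with $d/2<i<d$ can be prescribed. Their ring is an idealization, so it is not reduced, and it depends on the signs. They conjectured that $\beta_i=0$ for all $i\le d/2$ whenever the residue field is perfect \cite[Conjecture~3.3]{CK}. The evidence was Kurano's observation that this vanishing follows from the standard conjectures for cones over smooth projective varieties \cite[Remark~7.12]{K}.

Throughout the paper we put
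\[
r=\lfloor d/2\rfloor+1,\qquad s=d-r,\qquad
m(j)=\prod_{l\ \mathrm{prime}}l^{\lfloor j/(l-1)\rfloor}.
\]
Thus $m(j)=1,2,12,24,720,\dots$ is the denominator of the $j$-th Todd polynomial. Let $\Lambda_d\subset\QQ[t]$ be the additive group generated by the products
\[
\binom{t}{a_1}\binom{t}{a_2}\cdots\binom{t}{a_r},
\qquad a_1,\dots,a_r\ge1,\quad a_1+\cdots+a_r\le d .
\]
Our main result is the following.

\begin{Theorem}\label{HK}
Let $d$ be a positive integer and $p$ a prime.
\begin{enumerate}
\item Let $(R,\mm)$ be any $d$-dimensional Cohen-Macaulay local ring of characteristic $p$, and $I$ an $\mm$-primary ideal of finite projective dimension. There is $P\in\Lambda_d$ such that $\ell_R(R/I^{[p^e]})=P(p^e)$ for all $e\ge0$.
\item There is a $d$-dimensional normal toric local domain $(R,\mm)$ of characteristic $p$, regular away from $\mm$, with the following property. For every $P\in\Lambda_d$ and every sufficiently large integer $N$, some $\mm$-primary ideal $I$ of finite projective dimension satisfies
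\[
\ell_R(R/I^{[p^e]})=P(p^e)+Np^{de}\qquad\text{for all }e\ge0 .
\]
\item A polynomial $P=\sum_{i=0}^d\beta_it^i\in\QQ[t]$ lies in $\Lambda_d$ if and only if $P(\ZZ)\subset\ZZ$,
\[
\beta_i=0\ \text{ for } i\le d/2,\qquad\text{and}\qquad
m(i-r)\,m(d-i)\,\beta_i\in\ZZ\ \text{ for } r\le i\le d .
\]
\end{enumerate}
\end{Theorem}

Parts (1) and (3) prove the conjecture of Chan and Kurano, with no assumption on the residue field. Since $t^r,\dots,t^d\in\Lambda_d$, part (2) strengthens their theorem from prescribed signs to prescribed values, over one normal domain. The theorem also shows that $m(s)\,e_{HK}(I)$ is always an integer. No smaller multiplier works for all $R$ and $I$, as one sees from products of $\binom tl$ and $t$ for each prime $l$.

For example, $\Lambda_3$ consists of the polynomials $\beta_3t^3+\beta_2t^2$ with $2\beta_2\in\ZZ$ and $\beta_2+\beta_3\in\ZZ$. For $d=6$, the polynomial $t^4(t^2-1)/24+Nt^6$ is integer-valued and has no terms of degree at most $3$, yet it is not the Hilbert-Kunz polynomial of such an ideal for any $N\in\ZZ$.

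Part (1) is a special case of a statement about complexes. All modules below are finitely generated. For a Noetherian local ring $R$, let $C(R)$ be the class of bounded complexes of finite free modules with homology of finite length. Each $\FF\in C(R)$ gives an additive function
\[
\chi_\FF(M)=\sum_j(-1)^j\ell_R\bigl(H_j(\FF\otimes_RM)\bigr)
\]
on the Grothendieck group $G_0(R)$. In characteristic $p$, we write $\FF^{[p^e]}$ for the base change of $\FF$ along the $e$-th power of the Frobenius map $F$.

\begin{Theorem}\label{main}
Let $R$ be a Noetherian local ring containing a field, whose completion is equidimensional of dimension $d\ge1$. Let $\FF\in C(R)$ and let $M$ be an $R$-module.
\begin{enumerate}
\item If $\dim M\le d/2$, then $\chi_\FF(M)=0$.
\item If $R$ has characteristic $p$, there is $P_{\FF,M}\in\Lambda_d$ such that $\chi_{\FF^{[p^e]}}(M)=P_{\FF,M}(p^e)$ for all $e\ge0$.
\end{enumerate}
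\end{Theorem}

In the notation of \cite{K}, part (1) says that $\overline{\mathrm A_i(R)}_\QQ=0$ for $i\le d/2$. The bound $d/2$ is sharp by the examples of Dutta, Hochster and McLaughlin \cite{DHM} and of Roberts and Srinivas \cite{RS}. Nonvanishing above this bound is the starting point of the recent counterexamples of Ma \cite{Ma} and KC \cite{KC}.

The proof has three parts. The vanishing comes from the decomposition theorem \cite{BBD}. Our argument is dual to the lifting of algebraic cycles to intersection cohomology, which is due to Barthel, Brasselet, Fieseler, Gabber and Kaup \cite{BBFGK}; see also \cite{HS}.

The denominators are controlled by the integrality of the homological Chern character. Haution \cite{H} proved this at primes other than the characteristic $p$, and at $p$ in codimension less than $p(p-1)$. We obtain what we need at $p$ in every codimension by adapting Atiyah's power operation argument \cite{At}, with jets of order $p-1$ in place of the $p$-fold product. This is elementary, and does not use the recent results on motivic operations at the characteristic \cite{BH}. Conditions like those in Theorem~\ref{HK}\,(3) were found by Adams for connective $K$-theory \cite[Part~III, \S17]{Ad}. Lemma~\ref{arith} is a version of his computation, and we include a proof.

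Finally, the examples are obtained by descending classes from a resolution of singularities, a method of Roberts and Srinivas \cite{RS}, applied to a toric singularity with many exceptional components.

We do not determine the least admissible $N$ in Theorem~\ref{HK}\,(2), and we do not treat Theorem~\ref{main}\,(1) in mixed characteristic.

Section~2 proves Theorem~\ref{main}\,(1). Section~3 proves Theorem~\ref{main}\,(2) and Theorem~\ref{HK}\,(1). In Section~4 we deduce the rest of Theorem~\ref{HK} from Lemma~\ref{ring}, whose proof occupies Section~5.

\section{Numerical triviality in small dimensions}

We begin by passing to a geometric situation. Varieties are assumed to be integral.

\begin{Lemma}\label{reduce}
It suffices to prove Theorem~\ref{main} for $R=\OO_{X,x}$, where $x$ is a closed point of a $d$-dimensional projective variety $X$ over an algebraically closed field $k$.
\end{Lemma}

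\begin{proof}
We may complete $R$. Both assertions are additive in $M$, so we may take $M=R/\pp$ with $\pp$ prime. Dividing by a minimal prime contained in $\pp$, we may assume that $R$ is a complete domain.

Put $n=\dim M$. Choose a coefficient field $k_0$ and parameters $x_1,\dots,x_d$ with $x_{n+1},\dots,x_d\in\pp$. Let $k$ be the algebraic closure of $k_0$ and $A=k[[x_1,\dots,x_d]]$. Tensoring with $A$ over $k_0[[x]]$ preserves lengths. So we may instead assume that $R$ is a finite local $A$-algebra with residue field $k$, that $R$ embeds in some $A^c$ as a module, and that $x_{n+1},\dots,x_d$ kill $M$.

By Popescu's theorem \cite{P}, $A$ is a filtered colimit, along local maps, of local rings $B$ essentially smooth over $k[x]_{(x)}$. Each $B$ has residue field $k$ and a regular system of parameters $x_1,\dots,x_d,y_1,\dots,y_h$. The map $\widehat B\to A$ is onto, and its kernel is generated by a regular sequence. By Nakayama's lemma, a complex of finite free $B$-modules is therefore exact at every place where its base change to $A$ is exact.

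For $B$ large enough, $R$, $M$ and $\FF$ descend to a finite $B$-algebra $R_B$, a module $M_B$ killed by $x_{n+1},\dots,x_d$, and a free $R_B$-complex $\FF_B$ on which a power of each $x_i$ is null-homotopic. We also descend finite free $A$-resolutions of $M$ and $R$, the latter together with its map to $A^c$. The preceding paragraph then gives
\[
M_B\otimes^{\mathbf L}_BA\simeq M,\qquad R_B\subset B^c .
\]
In particular the local ring $R_B$ is equidimensional of dimension $d+h$.

Put $A'=B/(y)$, $R'=R_B/(y)$ and $\FF'=\FF_B\otimes_{R_B}R'$. The ring $R'$ is finite over $A'$, so it is equidimensional of dimension $d$ by Krull's height theorem. It is essentially of finite type over its residue field $k$. The class
\[
\mu=\sum_j(-1)^j[\operatorname{Tor}^B_j(M_B,A')]\in G_0(R')
\]
is a combination of modules of dimension at most $n$.

Let $C$ be a bounded complex of finite $B$-modules with homology supported on $V(x)$. Then $C\otimes_B^{\mathbf L}A$ and $C\otimes_B^{\mathbf L}A'$ have the same Euler characteristic. Indeed, the Grothendieck group of such complexes is $G_0(B/(x))=\ZZ[B/(x)]$, and both Euler characteristics equal $1$ on $B/(x)$. Taking $C=\FF_B\otimes_{R_B}M_B$ gives $\chi_\FF(M)=\chi_{\FF'}(\mu)$. In characteristic $p$ the same applies to every $\FF_B^{[p^e]}$. Taking prime filtrations once more replaces $R'$ by a domain, which has the required form.
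\end{proof}

In the rest of this section and in the next, $R=\OO_{X,x}$ is as in Lemma~\ref{reduce}, and $\FF\in C(R)$ is fixed. Spread $\FF$ out to a neighbourhood of $x$ on which it is exact away from $x$, and extend it by zero. The result is a perfect complex on $X$. As $X$ is projective, it is represented by a bounded complex $\mathcal F$ of vector bundles, exact on $X\setminus\{x\}$. Let $\xi\in K^0(X)$ be its class.

\begin{Fact}[{\cite[\S18.3]{F}}]\label{RR}
A coherent sheaf $\mathcal M$ on $X$ has Todd classes $\tau_i(\mathcal M)\in \mathrm A_i(X)_\QQ$. They vanish for $i>\dim\mathcal M$, and $\tau_i(\OO_Z)=[Z]$ for a subvariety $Z$ of dimension $i$. For $\eta\in K^0(X)$ we have
$\chi(X,\eta\cdot[\mathcal M])=\sum_i\int_X\ch_i(\eta)\cap\tau_i(\mathcal M)$.
\end{Fact}

Extend an $R$-module $M$ to a coherent sheaf $\mathcal M$ of the same dimension, and put
\begin{equation}\label{defP}
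P_M(t)=\sum_ic_i(M)t^i,\qquad c_i(M)=\int_X\ch_i(\xi)\cap\tau_i(\mathcal M).
\end{equation}
The Adams operations satisfy $\ch_i(\psi^a\xi)=a^i\ch_i(\xi)$. Hence $P_M(a)=\chi(X,\psi^a\xi\cdot[\mathcal M])$ for all integers $a\ge1$. Thus $P_M$ is integer-valued and $P_M(1)=\chi_\FF(M)$. In characteristic $p$, the operation $\psi^p$ is pull-back by Frobenius, by the splitting principle. Therefore
\begin{equation}\label{Frob}
P_M(p^e)=\chi_{\FF^{[p^e]}}(M)\qquad(e\ge0).
\end{equation}

\begin{Proposition}\label{vanish}
If $Z\subset X$ is a subvariety of dimension $i\le d/2$, then $\int_X\ch_i(\xi)\cap[Z]=0$.
\end{Proposition}

\begin{proof}
Spread $X$, $x$, $Z$ and $\mathcal F$ out over a finitely generated subring of $k$. After shrinking the base, $X$ and $Z$ are flat over it with geometrically integral fibres. The number in question is the coefficient of $a^i$ in $\chi(Z,\psi^a\xi|_Z)$, so it is the same on all geometric fibres. We may thus assume that $k$ is the algebraic closure of a finite field. Fix a prime $l$ invertible in $k$. We omit Tate twists.

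By de Jong's theorem \cite{dJ} there is a generically finite surjection $\pi\colon Y\to X$ with $Y$ a smooth projective variety. By the decomposition theorem \cite[5.3.8 and 5.4.5]{BBD}, $R\pi_*\Ql[d]$ is a direct sum of shifts of simple perverse sheaves. Write it as $K\oplus K'$, where $K$ collects the summands with support $X$. These summands are not shifted, because $\pi$ is finite over a dense open set. So $K$ is perverse, and it has no nonzero subobject supported at $x$, since $d\ge1$. Consequently
\begin{equation}\label{cosupport}
H^j_{\{x\}}(X,K)=0\qquad\text{for }j\le0 .
\end{equation}

The space $\Hom(\Ql[d],K\oplus K')=H^0(Y,\Ql)$ is one-dimensional, spanned by the adjunction map. The component of this map in $K$ is nonzero at the generic point. Hence $\Hom(\Ql[d],K')=0$, and $\pi^*$ factors as
\[
H^{2i}(X,\Ql)\longrightarrow H^{2i-d}(X,K)\longrightarrow H^{2i}(Y,\Ql).
\]
The $l$-adic class $\ch_i(\xi)$ restricts to zero on $X\setminus\{x\}$. Its image in the middle group therefore comes from $H^{2i-d}_{\{x\}}(X,K)$, which is zero by \eqref{cosupport}. Thus $\ch_i(\pi^*\xi)$ is homologically trivial on $Y$.

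Choose a subvariety $Z'\subset Y$ mapping onto $Z$ with finite degree $\delta>0$. The projection formula gives
\[
\delta\int_X\ch_i(\xi)\cap[Z]=\int_Y\ch_i(\pi^*\xi)\cap[Z']=0 .\qedhere
\]
\end{proof}

By Proposition~\ref{vanish} and Fact~\ref{RR},
\begin{equation}\label{range}
c_i(M)=0\qquad\text{unless}\quad r\le i\le\dim M .
\end{equation}
If $\dim M\le d/2$, then $P_M=0$, and so $\chi_\FF(M)=0$. This proves Theorem~\ref{main}\,(1).

\section{Denominators of the coefficients}

Assume now that $k$ has characteristic $p$. By \eqref{Frob}, the $c_i$ are well-defined additive functions on $G_0(R)$. Let $F_*$ denote restriction of scalars along Frobenius. Since $k$ is perfect, \eqref{Frob} also gives
\begin{equation}\label{push}
c_i(F_*\mu)=p^ic_i(\mu)\qquad(\mu\in G_0(R)).
\end{equation}

Let $\zeta\in\mathbb C$ be a primitive $p$-th root of unity and $\varpi=1-\zeta$. In $\ZZ[\zeta]$, each $1-\zeta^a$ with $p\nmid a$ is a unit times $\varpi$, and $\prod_{a=1}^{p-1}(1-\zeta^a)=p$.

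\begin{Lemma}\label{jets}
Let $S=R/\pp$ be a domain of dimension $n\ge1$. Let $\Phi_j\subset G_0(S)\otimes\QQ(\zeta)$ be the $\ZZ[\zeta]$-span of the classes of modules of dimension at most $j$. There are $y_j\in\Phi_j$ for $0\le j<n$, and $z\in\Phi_{n-1}$, such that
\[
F_*\Bigl([S]+\sum_{j<n}\varpi^{j-n}y_j\Bigr)=p^n\bigl([S]+z\bigr).
\]
\end{Lemma}

\begin{proof}
Write $S$ as a localization of $k[f_1,\dots,f_N]$, where $f_1,\dots,f_n$ is a separating transcendence basis of the fraction field $L$ of $S$. Form the graded polynomial ring
\[
\mathcal P=L[z_{j,a}\mid 1\le j\le n,\ 1\le a\le p-1],\qquad \deg z_{j,a}=a .
\]
It has a unique $k$-derivation $D$ with $Df_j=z_{j,1}$ and $Dz_{j,a}=z_{j,a+1}$ for $j\le n$, where $z_{j,p}=0$. This derivation has degree one. The derivation $D^p$ kills $f_1,\dots,f_n$ and all $z_{j,a}$, so $D^p=0$. Put
\[
J=S[D^af_j\mid 1\le j\le N,\ 1\le a\le p-1]\subset\mathcal P .
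\]
This graded domain is stable under $D$, and $J\otimes_SL=\mathcal P$. In particular $\dim J\le n+(p-1)n=pn$.

\medskip\noindent{\bf Step 1.}
For a finite graded $J$-module $E$, let $h_E(T)=\sum_a[E_a]T^a$, with coefficients in $G_0(S)$. By the Hilbert-Serre argument, this is a Laurent polynomial divided by a product of factors $1-T^a$ with $1\le a<p$. Hence $h_E(\zeta)$ is defined. We claim that
\begin{equation}\label{pole}
h_E(\zeta)\in\sum_{j\le\dim E}\varpi^{j-\dim E}\,\Phi_j .
\end{equation}
We use induction on $\dim E$. By a graded prime filtration, we may assume that $E$ is a quotient domain of $J$. If $E=E_0$, the claim is clear. Otherwise some generator $b$ of degree $a$, with $1\le a<p$, is nonzero in $E$. Then $(1-\zeta^a)h_E(\zeta)=h_{E/bE}(\zeta)$ and $\dim E/bE<\dim E$, which proves \eqref{pole}.

Since $J\otimes_SL=\mathcal P$, the rank of $h_J(\zeta)$ is $\prod_{a=1}^{p-1}(1-\zeta^a)^{-n}=p^{-n}$. We have $\Phi_j=\Phi_n=\ZZ[\zeta][S]+\Phi_{n-1}$ for $j\ge n$, and $p^n$ is a unit times $\varpi^{(p-1)n}$. So \eqref{pole} yields
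\begin{equation}\label{hJ}
p^nh_J(\zeta)=[S]+\sum_{j<n}\varpi^{j-n}y_j,\qquad y_j\in\Phi_j .
\end{equation}

\noindent{\bf Step 2.}
We show that $F_*h_J(\zeta)\in\Phi_n$. For $1\le j\le N$ and $1\le a\le p-1$, put
\[
w_{j,a}=D^{p-1}\bigl((D^{a-1}f_j)^{p-1}\bigr).
\]
This element is killed by $D$, and its degree $a(p-1)$ is prime to $p$. By the Leibniz rule,
\[
w_{j,a}\equiv(p-1)!\,(D^af_j)^{p-1}\pmod{(D^{a+1}f_j,\dots,D^{p-1}f_j)J}.
\]
By descending induction on $a$, every $D^af_j$ with $a\ge1$ is nilpotent modulo the $w_{j,a}$. As $S$ is finite over $S^p$, it follows that $J$ is finite over $C=S^p[w_{j,a}]$. The map $D$ is $C$-linear.

For $0\le b<p$, let $E^b=\ker D\cap D^b(J)$, where the kernel is taken in $J$. These are finite graded $C$-modules, and $E^0\supset\cdots\supset E^{p-1}$. If $Dx=0$, then $D^{p-1}(u)\,x=D^{p-1}(ux)$ for every $u\in J$. Hence each $w_{j,a}$ kills $E^0/E^{p-1}$. So each $E^0/E^b$ is a finite $S^p$-module and lives in finitely many degrees.

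The map $D^b$ identifies $\ker D^{b+1}/\ker D^b$ with $E^b$, raising degrees by $b$. Taking Hilbert series in $G_0(S^p)\cong G_0(S)$, we obtain
\[
F_*h_J(T)=\Bigl(\sum_{b=0}^{p-1}T^{-b}\Bigr)h_{E^0}(T)-\sum_{b=0}^{p-1}T^{-b}h_{E^0/E^b}(T).
\]
The denominator of $h_{E^0}$ is a product of factors $1-T^{a(p-1)}$ with $1\le a<p$, none of which vanishes at $\zeta$. So the first term vanishes at $\zeta$. The second term is a Laurent polynomial. Thus $F_*h_J(\zeta)\in\Phi_n$.

Finally, $F_*$ multiplies ranks by $p^n$, so $F_*h_J(\zeta)$ has rank one. It therefore equals $[S]+z$ with $z\in\Phi_{n-1}$. Together with \eqref{hJ}, this proves the lemma.
\end{proof}

\begin{Proposition}\label{denom}
If $\dim M\le n$ and $r\le i\le n$, then $m(i-r)\,m(n-i)\,c_i(M)\in\ZZ$.
\end{Proposition}

\begin{proof}
Fix a prime $l$, with valuation $v$ normalized by $v(l)=1$. We first prove the following statement, for a fixed $i$ and a fixed integer $b$.
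\begin{itemize}
\item[$(*)$] If $v(c_i(M))\ge-b$ whenever $\dim M\le i$, then for all $n\ge i$ we have $v(c_i(M))\ge-b-\frac{n-i}{l-1}$ whenever $\dim M\le n$.
\end{itemize}

Suppose $l\ne p$. By \cite[Theorem~4.2]{H}, the class $l^{\lfloor(n-i)/(l-1)\rfloor}\tau_i(\mathcal M)$ is a $\ZZ_{(l)}$-linear combination of $i$-dimensional subvarieties $Z$. For each of them $\int_X\ch_i(\xi)\cap[Z]=c_i(\OO_{Z,x})$, and $(*)$ follows.

Suppose $l=p$, and extend $v$ to $\QQ(\zeta)$, so that $v(\varpi)=1/(p-1)$. We use induction on $n$. We may assume that $n>i$ and that $M=S$ is as in Lemma~\ref{jets}. Applying $c_i$ to that lemma and using \eqref{range} and \eqref{push}, we get
\[
(1-p^{n-i})\,c_i(S)=p^{n-i}c_i(z)-\sum_{j=i}^{n-1}\varpi^{j-n}c_i(y_j).
\]
By induction, each term on the right has valuation at least $-b-\frac{n-i}{p-1}$. Since $v(1-p^{n-i})=0$, this proves $(*)$.

We now prove the proposition by induction on $n$. If $i<n$, the induction hypothesis lets us apply $(*)$ with $b=\lfloor(i-r)/(l-1)\rfloor$. This gives the claim, since valuations of rational numbers are integers. If $i=n$, we have
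\[
c_n(M)=P_M(1)-\sum_{j=r}^{n-1}c_j(M)
\]
by \eqref{range}. Here $P_M(1)\in\ZZ$, and each $m(j-r)m(n-j)$ divides $m(n-r)$.
\end{proof}

To compare these conditions with $\Lambda_d$, put
\[
g_j=\frac1t\binom{t}{j+1}\qquad(j\ge0),
\]
and let $\Gamma_n$ be the group generated by all products $g_{j_1}\cdots g_{j_h}$ with $j_1+\cdots+j_h\le n$. Then $g_0=1$, $t=2g_1+1\in\Gamma_1$, and $\Gamma_n\Gamma_{n'}\subset\Gamma_{n+n'}$. A generator of $\Gamma_s$ has at most $s<r$ nonconstant factors, so
\begin{equation}\label{LG}
\Lambda_d=t^r\,\Gamma_s .
\end{equation}

\begin{Lemma}\label{arith}
Let $P=\sum_{i=r}^d\beta_it^i$ be integer-valued, with $m(i-r)m(d-i)\beta_i\in\ZZ$ for all $i$. Then $P\in\Lambda_d$.
\end{Lemma}

\begin{proof}
Fix a prime $l$ with valuation $v$. By \eqref{LG}, it suffices to show that $P/t^r\in\ZZ_{(l)}\Gamma_s$.

\medskip\noindent{\bf Step 1.}
We claim that
\begin{equation}\label{delta}
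g^l-g\in l\,\Gamma_{ln+l-1}\qquad\text{for all }g\in\Gamma_n .
\end{equation}
The series $f(x)=((1+x)^t-1)/t=\sum_jg_jx^{j+1}$ satisfies
\[
f\bigl((1+x)^l-1\bigr)=\sum_{c=1}^l\binom lc t^{c-1}f(x)^c .
\]
Put $N=lj+l-1$. The coefficient of $x^{N+1}$ in $f^c$ lies in $\Gamma_{N+1-c}$. Comparing coefficients of $x^{N+1}$ therefore gives $g_j\equiv t^{l-1}g_j^l$ modulo $l\Gamma_N$. For $j=0$ this says
\begin{equation}\label{u1}
t^{l-1}-1\in l\,\Gamma_{l-1}.
\end{equation}
Hence \eqref{delta} holds for $g=g_j$ and $n=j$. It passes to products because $g^lh^l-gh=(g^l-g)h^l+g(h^l-h)$, and to sums and differences by the binomial theorem.

\medskip\noindent{\bf Step 2.}
Define $u_1=(t^{l-1}-1)/l$ and $u_{j+1}=(u_j^l-u_j)/l$, and put $\sigma_j=(l^j-1)/(l-1)$. By \eqref{delta} and \eqref{u1}, $u_j\in\Gamma_{(l-1)\sigma_j}$. Also $u_j$ takes integer values at integers prime to $l$, and $l^{\sigma_j}u_j$ is a monic element of $\ZZ[t^{l-1}]$ of degree $l^{j-1}$ in $t^{l-1}$.

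Given $a\ge0$, consider the monomials $\prod u_j^{a_j}$ with $\sum a_jl^{j-1}=a$, and call $\sum a_j\sigma_j$ the weight. If the $a_j$ are the digits of $a$ in base $l$, the weight is $a+v(a!)$. Replacing a factor $u_{j+1}$ by $u_j^l$ lowers the weight by one, and this process ends at $u_1^a$. Hence, for every integer $\sigma$ with $a\le\sigma\le a+v(a!)$, there is such a monomial $u_{a,\sigma}$ of weight $\sigma$. It lies in $\Gamma_{(l-1)\sigma}$, and $l^\sigma u_{a,\sigma}\in\ZZ[t^{l-1}]$ is monic of degree $a$ in $t^{l-1}$.

\medskip\noindent{\bf Step 3.}
Consider the polynomials $g\in\QQ[t]$ of degree at most $s$ such that
\begin{itemize}
\item[(a)] $g(c)\in\ZZ_{(l)}$ for all integers $c$ prime to $l$;
\item[(b)] if $j\equiv\epsilon\pmod{l-1}$ with $0\le\epsilon<l-1$, then the coefficient of $t^j$ has valuation at least $-\lfloor(s-\epsilon)/(l-1)\rfloor$.
\end{itemize}
The hypotheses show that $P/t^r$ is one of them. We prove by induction on the degree that each of them lies in $\ZZ_{(l)}\Gamma_s$.

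Let $g\ne0$ have degree $\epsilon+a(l-1)$, with $0\le\epsilon<l-1$, and leading coefficient $\gamma$. Summing over the $(l-1)$-th roots of unity $\omega\in\ZZ_l$, write
\[
\frac1{l-1}\sum_\omega\omega^{-\epsilon}g(\omega t)=t^\epsilon\,\tilde g(t^{l-1}).
\]
By (a) and continuity, $g(\ZZ_l^\times)\subset\ZZ_l$. Every element of $1+l\ZZ_l$ is an $(l-1)$-th power, so the polynomial $\tilde g(1+lx)$ maps $\ZZ_l$ to $\ZZ_l$. It has degree $a$ and leading coefficient $l^a\gamma$. Taking its $a$-th difference gives $a!\,l^a\gamma\in\ZZ_l$. Together with (b), this shows that $v(\gamma)\ge-\sigma$, where
\[
\sigma=\min\bigl\{a+v(a!),\ \lfloor(s-\epsilon)/(l-1)\rfloor\bigr\}\ge a .
\]
The polynomial $l^\sigma\gamma\,t^\epsilon u_{a,\sigma}$ lies in $\ZZ_{(l)}\Gamma_s$, satisfies (a) and (b), and has the same leading term as $g$. Subtracting it from $g$ completes the induction.
\end{proof}

By \eqref{range}, Proposition~\ref{denom} with $n=d$, and Lemma~\ref{arith}, we have $P_M\in\Lambda_d$. In view of \eqref{Frob}, this proves Theorem~\ref{main}\,(2).

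To deduce Theorem~\ref{HK}\,(1), let $\FF$ be a finite free resolution of $R/I$. Then $\FF^{[p^e]}$ resolves $R/I^{[p^e]}$ by \cite[Th\'eor\`eme~I.1.7]{PS}. The completion of a Cohen-Macaulay local ring is equidimensional, so we may take $P=P_{\FF,R}$.

\section{Ideals with a prescribed Hilbert-Kunz function}

If $d\le2$, then $\Lambda_d=\ZZ t^d$ and Theorem~\ref{HK}\,(3) is clear. Part (2) then holds for $R=k[x_1,\dots,x_d]_{(x)}$ with the ideals $(x_1^N,x_2,\dots,x_d)$. From now on let $d\ge3$, and let $k$ be an algebraically closed field of characteristic $p$. The following lemma is proved in Section~5.

\begin{Lemma}\label{ring}
There is a $d$-dimensional normal affine toric variety over $k$, smooth away from a torus-fixed point, whose local ring $R$ at that point has the following property: every element of $\Lambda_d$ equals $P_{\FF,R}$ for some $\FF\in C(R)$.
\end{Lemma}

This ring is of the kind considered in Section~3. So \eqref{range} and Proposition~\ref{denom} show that the conditions in Theorem~\ref{HK}\,(3) are necessary. They are sufficient by Lemma~\ref{arith}.

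It remains to prove Theorem~\ref{HK}\,(2) for this $R$, which is Cohen-Macaulay by \cite{Ho}. Steps~1 and~2 below are known arguments (see \cite[Proposition~2]{RS} and Kumar's method in \cite[Lemma~9.10]{Sr}). We repeat them to keep track of the leading coefficient.

For a perfect complex $Q$ with homology of finite length, write $\varphi_Q=P_{\FF,R}$, where $\FF\in C(R)$ represents $Q$. This is additive on exact triangles. If $Q=R/I$, it is the Hilbert-Kunz polynomial of $I$. Fix parameters $y_1,\dots,y_d$, and put $c=\ell_R(R/(y))$ and $K_a=R/(y_1^a,\dots,y_d^a)$. The module $R/(y_1^{a_1},\dots,y_d^{a_d})$ has polynomial $ca_1\cdots a_d\,t^d$. Let $\FF\in C(R)$.

\medskip\noindent{\bf Step 1.}
We find a nonzero module $Q$ of finite length and finite projective dimension with $\varphi_Q\equiv\varphi_\FF$ modulo $c\ZZ t^d$.

Let $H_j(\FF)$ be the lowest nonzero homology module. Since $R\Gamma_\mm\FF\simeq\FF$, we have
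\[
\varinjlim_a\Hom_{D(R)}(K_a[j],\FF)=H_j(\FF).
\]
So some map $K_a^{\oplus b}[j]\to\FF$ is surjective on $H_j$. Its cone has no homology in degrees at most $j$, and has the same homology as $\FF$ in degrees greater than $j+1$. Its polynomial is congruent to $\varphi_\FF$. Repeating this, we reach a complex with homology in at most one degree, and one more repetition makes that degree even if necessary. Let $Q$ be the direct sum of this homology module and $K_1$.

\medskip\noindent{\bf Step 2.}
We make $Q$ cyclic. Suppose that $Q$ has generators $q_1,\dots,q_b$ with $b\ge2$. Choose $a$ so that $\mathfrak a=(y_1^a,\dots,y_d^a)$ kills $Q$. Since $\mathfrak a/\mathfrak a^2$ is free over $K_a$, there is a map $\mathfrak a\to Q$ sending $y_1^a$ to $q_1$, $y_2^a$ to $q_2$, and the other $y_i^a$ to zero. Pushing out $0\to\mathfrak a\to R\to K_a\to0$ along it gives
\[
0\to Q\to Q'\to K_a\to0 .
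\]
The module $Q'$ is generated by $q_3,\dots,q_b$ and the image of $1$. By induction we obtain an $\mm$-primary ideal $I$ of finite projective dimension with $\varphi_{R/I}\equiv\varphi_\FF$ modulo $c\ZZ t^d$.

\medskip\noindent{\bf Step 3.}
We adjust the leading coefficient. Choose $a$ with $J_a=(y_1^a,\dots,y_{d-1}^a)\subset I$. For $b\ge1$ put $I'=J_a+y_d^bI$. Since $y_d$ is regular modulo $J_a$, the sequence
\[
0\to R/I\xrightarrow{\;y_d^b\;}R/I'\to R/(J_a,y_d^b)\to0
\]
is exact. Thus $I'$ has finite projective dimension, and $\varphi_{R/I'}=\varphi_{R/I}+ca^{d-1}b\,t^d$. Since $J_{a+1}\subset I'$, we can repeat the operation and add $c(a+1)^{d-1}b'\,t^d$ for any $b'\ge1$. As $a$ and $a+1$ are coprime, $\varphi_\FF+cNt^d$ is the Hilbert-Kunz polynomial of an ideal of finite projective dimension for every sufficiently large $N$.

Given $P\in\Lambda_d$, apply this to complexes with polynomials $P+jt^d$ for $0\le j<c$, which exist by Lemma~\ref{ring}. This proves Theorem~\ref{HK}\,(2).

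\medskip
Some lower bound on $N$ is necessary, since lengths are positive. Our construction does not make it explicit.

\begin{Question}
Given $P\in\Lambda_d$, what is the least $N$ for which $P+Nt^d$ is the Hilbert-Kunz polynomial of an ideal of finite projective dimension in some $d$-dimensional Cohen-Macaulay local ring?
\end{Question}

\section{Proof of Lemma~\ref{ring}}

Here $1\le s\le r-1$. We call $V$ a \emph{model} if it is obtained from $\Aff^{s+1}$ by blowing up the origin and then successively blowing up smooth torus-invariant centres over the origin. The fibre $E\subset V$ over the origin is connected, and its components are smooth projective toric varieties of dimension $s$.

For a line bundle $L$, put $\theta(L)=\sum_{a\ge0}g_a\,(L-1)^a$, where the $g_a\in\QQ[t]$ are as in Section~3. Let $W$ be a component of $E$, let $L_0=\OO_V(-W)$, and let $L=(L_1,\dots,L_{r-1})$ be a tuple of line bundles on $V$. Define
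\begin{equation}\label{PWL}
P_{W,L}(t)=t^r\,\chi\bigl(W,\theta(L_0)\theta(L_1)\cdots\theta(L_{r-1})\bigr).
\end{equation}
Any product of more than $s$ factors of the form $L_j-1$ vanishes in $K^0(W)$. So the sum is finite, and $P_{W,L}\in t^r\Gamma_s=\Lambda_d$.

\begin{Claim}\label{descend}
Let $V$ be a model and let $L_1,\dots,L_{r-1}$ be ample on $V$. Then
\[
X=\spec\bigoplus_{n_1,\dots,n_{r-1}\ge0}H^0\bigl(V,L_1^{n_1}\otimes\cdots\otimes L_{r-1}^{n_{r-1}}\bigr)
\]
is a $d$-dimensional normal affine toric variety, smooth away from a torus-fixed point $x$. Put $R=\OO_{X,x}$. For each component $W$ of $E$, there is $\FF\in C(R)$ with $P_{\FF,R}=P_{W,L}$.
\end{Claim}

\begin{proof}
Let $Y=\spec_V\operatorname{Sym}(L_1\oplus\cdots\oplus L_{r-1})$. This is a smooth toric variety of dimension $(s+1)+(r-1)=d$, and $X=\spec H^0(Y,\OO_Y)$. We regard $V$ as the zero section of $Y$.

Some power of each $L_j$ is globally generated, so $Y$ is finite over some $V\times\Aff^N$. Hence $Y$ is proper over an affine space, and $\pi\colon Y\to X$ is proper with connected fibres. A complete curve in $Y$ maps finitely onto a curve in $E$. It lies in the zero section, because each $L_j^{-1}$ has negative degree on it. Thus $\pi$ contracts $E$ to a point $x$ and identifies $U=Y\setminus E$ with $X\setminus\{x\}$. Since $\pi$ is a proper birational toric morphism, $R\pi_*\OO_Y=\OO_X$ by \cite[\S3.5]{F2}.

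We next show that $[\OO_W]=0$ in $K_0(Y)$. Restriction to the zero section is an isomorphism $K_0(Y)\to K_0(V)$, and it sends this class to $[\OO_W]\prod_{j=1}^{r-1}(1-L_j)$. As $r-1\ge\dim W$, this is a combination of classes of points of $E$. All points of $E$ have the same class, because $E$ is connected and its components are smooth projective toric varieties. The strict transform of a line through the origin is a closed copy of $\Aff^1$ in $V$ meeting $E$, so this common class is zero.

The localization sequences of Thomason and Trobaugh \cite[Theorem~7.4]{TT} give a commutative diagram with exact rows
\[
\begin{array}{ccccc}
K_1(U)&\longrightarrow&K_0(X\text{ on }x)&\longrightarrow&K_0(X)\\
\|&&\downarrow{\scriptstyle\pi^*}&&\downarrow\\
K_1(U)&\longrightarrow&K_0(Y\text{ on }E)&\longrightarrow&K_0(Y).
\end{array}
\]
Hence there is a perfect complex $\mathcal F$ on $X$, supported at $x$, with $\pi^*[\mathcal F]=[\OO_W]$ in $K_0(Y\text{ on }E)$. Let $\FF\in C(R)$ represent its stalk at $x$, and put $q=p^e$. Frobenius commutes with $\pi$ and is flat on $Y$. So the projection formula gives
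\[
P_{\FF,R}(q)=\chi(Y,F^{e*}\OO_W)
=\sum_{0\le n_0,\dots,n_{r-1}<q}\chi\bigl(W,L_0^{n_0}\otimes\cdots\otimes L_{r-1}^{n_{r-1}}\bigr).
\]
Since $\sum_{n<q}L_j^n=\sum_a\binom q{a+1}(L_j-1)^a$, the right side is $P_{W,L}(q)$.
\end{proof}

We now choose a particular model $V_0$. Blow up the origin, and then blow up the strict transforms of the coordinate subspaces of dimensions $0,1,\dots,s-2$ of the exceptional $\PP^s$, in this order. Let $W\subset V_0$ be the strict transform of this $\PP^s$. It is the permutohedral variety, on which every coordinate projection of $\PP^s$ becomes a morphism. Every line bundle on $W$ extends to $V_0$, since each invariant prime divisor of $W$ is cut out by one of $V_0$.

\begin{Claim}\label{generate}
The polynomials $P_{W,L}$, with $L_1,\dots,L_{r-1}$ ample on $V_0$, generate $\Lambda_d$.
\end{Claim}

\begin{proof}
Let $\Lambda'$ be the group they generate. Let $L$ be an arbitrary tuple and $H$ an ample line bundle. Replacing every $L_j$ by $L_j\otimes H^N$ in \eqref{PWL} gives a polynomial function of $N$, whose values lie in $\Lambda'$ for large $N$. A sufficiently high finite difference of this function vanishes. By descending induction, all its values lie in $\Lambda'$. Thus $P_{W,L}\in\Lambda'$ for every $L$.

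We show that $t^rg_{b_1}\cdots g_{b_h}\in\Lambda'$ whenever $h\ge0$, all $b_j\ge1$, and $\sum b_j\le s$. We use descending induction on $h$, the assertion being vacuous for $h>s$. For fixed $h$ we use ascending induction on $\sum b_j$.

Choose disjoint sets $T_j\subset\{1,\dots,s\}$ with $|T_j|=b_j$. The projections to the coordinates in $\{0\}\cup T_j$ define a morphism $f\colon W\to\prod_j\PP^{b_j}$. It is a birational toric morphism onto $\prod_j\PP^{b_j}\times\PP^{s-\sum b_j}$ followed by a projection, so $Rf_*\OO_W=\OO$. Let $H_j$ be the pull-back of $\OO_{\PP^{b_j}}(1)$, extended to $V_0$.

Since $h\le r-1$, we may take $L_j\in\{\OO,H_j\}$ for $1\le j\le h$ and $L_j=\OO$ for $j>h$. We have $\theta(\OO)=1$, so an alternating sum of the resulting $P_{W,L}$ equals
\[
t^r\,\chi\Bigl(W,\theta(L_0)\prod_{j=1}^h(\theta(H_j)-1)\Bigr)\in\Lambda' .
\]
This is an integer combination of the products $t^rg_{a_0}g_{a_1}\cdots g_{a_h}$ with $a_0\ge0$, $1\le a_j\le b_j$ for $j\ge1$, and $a_0+\cdots+a_h\le s$. The term indexed by $(0,b_1,\dots,b_h)$ has coefficient
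\[
\chi\Bigl(\prod_j\PP^{b_j},\prod_j(H_j-1)^{b_j}\Bigr)=1 .
\]
Every other term has either $h+1$ nonconstant factors $g_a$, or $h$ such factors with smaller total degree. Those terms lie in $\Lambda'$ by induction. By \eqref{LG}, $\Lambda'=\Lambda_d$.
\end{proof}

It remains to place enough copies of $W$ in one model. By Claim~\ref{generate}, there are finitely many ample tuples $L^{(1)},\dots,L^{(N)}$ on $V_0$ whose polynomials $P_{W,L^{(\alpha)}}$ generate $\Lambda_d$. Since $\Aff^{s+1}\setminus\{0\}$ has trivial Picard group, we can write $L_j^{(\alpha)}=\OO(D_j^{(\alpha)})$ with $D_j^{(\alpha)}$ supported over the origin.

By repeatedly blowing up fixed points, choose a model $V_1$ with distinct torus-fixed points $v_1,\dots,v_N$. Each $v_\alpha$ has an invariant neighbourhood isomorphic to $\Aff^{s+1}$ and containing no other fixed point. Perform the blow-ups defining $V_0$ in each of these neighbourhoods. This gives a model $V$ and a morphism $\rho\colon V\to V_1$, with a copy $W_\alpha$ of $W$ over each $v_\alpha$.

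Regard $D_j^{(\alpha)}$ as a divisor on $V$ lying over $v_\alpha$. Then $\sum_\alpha D_j^{(\alpha)}$ is $\rho$-ample. Hence, for a sufficiently ample line bundle $H$ on $V_1$, all the bundles
\[
L_j=\OO_V\Bigl(\sum_\alpha D_j^{(\alpha)}\Bigr)\otimes\rho^*H\qquad(1\le j\le r-1)
\]
are ample. On $W_\alpha$, the bundles $L_j$ and $\OO_V(-W_\alpha)$ restrict to $L_j^{(\alpha)}|_W$ and $\OO_{V_0}(-W)|_W$. Therefore $P_{W_\alpha,L}=P_{W,L^{(\alpha)}}$.

Let $R$ be the ring that Claim~\ref{descend} attaches to $V$ and $L$. The polynomials $P_{\FF,R}$ with $\FF\in C(R)$ form a group, by direct sums and shifts. This group contains a set of generators of $\Lambda_d$, and Lemma~\ref{ring} follows. \qed

\end{document}
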